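# Shortest Paths on Nonconvex Polyhedral Surfaces in Truly Subquadratic Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We compute exact shortest paths from a source to all vertices of a genus-zero polyhedral surface with $n$ triangles in deterministic $\tilde O(n^{15/8})$ time. (The notation $\tilde O(\cdot)$ suppresses polylogarithmic factors.) The surface may be nonconvex, may have boundary, and need not be in general position. The best established bound, for terrains as well as for closed surfaces, has been $O(n^2)$ since 1990. One of our tools resembles the external Voronoi diagrams used in distance oracles for planar graphs.

## 1 Introduction

Finding a shortest path along a polyhedral surface is a basic problem of computational geometry, with applications in terrain navigation, robotics and mesh processing. Such a path may cross an edge at any point, so it cannot be found by searching the graph of edges.

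The standard approach follows a wavefront as it expands from the source. The wavefront consists of $O(n)$ circular waves, but each wave may cross $\Omega(n)$ edges. Any algorithm that moves individual waves one triangle at a time therefore needs quadratic time.

One can do better by accepting an approximation. Varadarajan and Agarwal [21] used a separator decomposition of the surface to obtain a constant-factor approximation in subquadratic time. In this work we insist on exact answers.

**Exact shortest paths on polyhedral surfaces.** Sharir and Schorr [20] gave a polynomial algorithm for convex polytopes, and O'Rourke, Suri and Booth [16] gave one for nonconvex surfaces. Mitchell, Mount and Papadimitriou [14] reduced the time to $O(n^2\log n)$, and Chen and Han [5] to $O(n^2)$. Faster algorithms are known under geometric restrictions. Schreiber and Sharir [18] obtained $O(n\log n)$ time for convex polytopes, and Schreiber [17] extended this bound to certain well-shaped nonconvex polyhedra.

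For arbitrary surfaces, Kapoor [11] announced an $O(n\log^2 n)$ algorithm in 1999. To our knowledge no complete version has appeared, and later work treats the claim as unverified; see the discussions in [18, 2]. We therefore take $O(n^2)$ to be the state of the art. Whether a truly subquadratic algorithm can be established has remained a long-standing question.

**Our results and techniques.** We answer this question for all surfaces of genus zero, with running time $\tilde O(n^{15/8})$ (Theorem 9).

We cut the surface into pieces of $O(r)$ triangles and track the wavefront only on the $O(n/\sqrt r)$ edges between pieces. Each such edge is crossed by $\tilde O(n)$ waves. The challenge is to move a wave across a whole piece in amortized polylogarithmic time. A wave may split at many vertices of the piece, and most of the resulting fragments are eventually overtaken by other waves. We cannot afford to generate them.

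**Voronoi diagrams.** Following Cabello [3], Voronoi diagrams have become a central tool for distances in planar graphs [9]. Charalampopoulos, Gawrychowski, Mozes and Weimann [4] introduced *external* Voronoi diagrams, which underlie the almost optimal distance oracles [4, 13, 15]. Such a diagram has its sites on the boundary of a piece, takes its weights from the inside, and partitions the outside. Its size depends only on the number of sites. A single point location in it replaces a search through the piece. Their main difficulty is evaluating distances in the outside.

We use a similar structure for waves. For a group of destinations inside a piece, we store the external diagram of an entry edge, weighted by the distance to that group. Locating the centre of a wave in this diagram tells us when the wave first reaches the group. Distances in the outside are now easy, because the route of the wave unfolds into a plane.

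Two known ideas also enter the algorithm. To decide which wave is responsible for which destinations, we use a continuous analogue of the Monge heap of Fakcharoenphol and Rao [8]. To list the routes through a piece, we adapt the enumeration of edge sequences on convex polytopes by Agarwal, Aronov, O'Rourke and Schevon [1].

Section 2 contains preliminaries. Section 3 shows how to cross a piece, Section 4 gives the algorithm, and Section 5 constructs the routes.

## 2 Preliminaries

The input is a connected triangulated polyhedral surface $\mathcal S\subset\mathbb R^3$, homeomorphic to a sphere with zero or more disks removed. The source $s$ is a vertex. Any other point of interest can be made a vertex by splitting triangles. We write $d(x)$ for the distance from $s$ to $x$ along $\mathcal S$. We use the real RAM in which roots of constant-degree polynomials are computed and compared in constant time.

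**Pieces and gates.** Close each boundary cycle with a dummy vertex and dummy triangles. The result is a triangulated sphere. An $r$-division with few holes [12] partitions its triangles, in linear time, into $O(n/r)$ regions. Each region has $O(r)$ triangles and $O(\sqrt r)$ boundary vertices, and its complement has $O(1)$ components, called *holes*.

A *gate* is an edge between two triangles of $\mathcal S$ from different regions. There are $O(n/\sqrt r)$ gates. Cutting $\mathcal S$ along them yields connected surfaces called *pieces*. A vertex may have several copies in the pieces, but there are $O(n)$ copies in all.

**Sleeves and shortest paths.** A *sleeve* is a sequence of triangles in which consecutive triangles share an edge, and no triangle is entered and left through the same edge. It can be unfolded into the plane, possibly with overlap. A *segment* is a path that is straight after unfolding. It is *vertex-free* if its interior contains no vertex. The *last segment* of a shortest path is its maximal vertex-free suffix.

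**Observation 1.** The following hold on $\mathcal S$ and on every piece.

(a) A shortest path is straight except at vertices. Hence, if a shortest path from $z$ continues past a non-vertex point $p$, then all shortest paths from $z$ to $p$ arrive in the same direction.

(b) A shortest path meets each edge in a connected set.

Part (b) holds because edges are straight in $\mathbb R^3$. We run the following classical algorithm on individual pieces.

**Theorem 2 ([14]).** Given a vertex $v$ of a piece $R$, in $O(r^2\log r)$ time one can compute shortest paths in $R$ from $v$ to all vertices, and divide each gate of $R$ into $O(r)$ closed intervals of positive length. Each interval has a vertex $u$, its *root*, such that for every $x$ in the interval, a shortest path from $v$ to $u$ followed by a segment from $u$ to $x$ is shortest. These segments either run along the gate or traverse a common sleeve. They are vertex-free when $x$ is interior to the interval. Each path and sleeve can be listed in $O(r)$ time.

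**Tracing a lower envelope.** A *wave function* on a gate is a function $g(x)=w+|cx|$ on a closed interval of positive length. Here $w$ is a number and $c$ is a point in a plane containing the gate. Two wave functions coincide on an interval or meet at most twice.

Our algorithm has a *clock* that never decreases. An *offer* is a monotone wave function that arrives when the clock is no larger than any of its values. An *arc* of a lower envelope is a maximal portion contributed by one function.

**Lemma 3.** The lower envelope of $N=n^{O(1)}$ offers on a gate can be traced online in $\tilde O(N)$ time. Each arc is *announced*, by giving its offer and its lowest point, when the clock reaches its lowest value. Some announced arcs may have length zero. If $K$ distinct offers are ever announced, there are $\tilde O(K)$ announcements.

*Proof.* Place the offers, in order of arrival, at the leaves of a binary tree of depth $O(\log n)$. View the clock as a horizontal line moving up through their graphs. Each node runs a standard plane sweep over the envelopes of its two children, and tells its parent whenever an arc of its own envelope starts or ends. Ties favour the earlier offer, and simultaneous events are handled bottom-up.

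Future offers lie on or above the sweep line, so they are not needed in advance. By the Davenport–Schinzel bounds [19], a node with $k$ offers below it has $\tilde O(k)$ events. An offer that arrives touching the sweep line touches it in a single point, and so causes $O(1)$ further changes per level.

At the root, the arcs of positive length form the envelope of at most $K$ functions. An arc of length zero is replaced by an offer arriving at the same instant. That offer is then announced, and we charge the arc to it. ∎

## 3 Crossing a piece in polylogarithmic time

Fix a gate $e$ and a piece $R$ incident to it. A *passage* is a vertex-free segment from an interior point of $e$ to an interior point of another gate of $R$ that is a shortest path in $R$. We prove the next lemma in Section 5.

**Lemma 4.** In $\tilde O(r^4)$ time one can construct $m=O(r^3)$ sleeves in $R$, each with $O(r)$ triangles. Each starts at $e$ and ends at a gate or at a vertex that is not an endpoint of $e$. Moreover:

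(i) Every passage traverses one of these sleeves, ending at its gate.

(ii) Let $x$ be interior to $e$, and let $v$ be a vertex of $R$ that is not an endpoint of $e$. If all shortest $x$-to-$v$ paths in $R$ are vertex-free, then one of them traverses one of these sleeves, ending at $v$.

**The unfolded piece.** Merge common prefixes of the sleeves into a tree, and glue together one triangle for each tree node. This gives a flat disk $U$, whose boundary consists of $e$ and a chain $\Gamma$. The ends of the sleeves are edges and vertices of $\Gamma$. We call them *targets* and number them $t_1,\dots,t_m$ from left to right. Only $t_1$ and $t_m$ can touch $e$.

Let $\delta$ denote distance in $U$. Every path in $U$ maps to a path of the same length in $R$. For $x\le x'$ on $e$ and $y\le y'$ on $\Gamma$, the shortest $x$-to-$y'$ and $x'$-to-$y$ paths intersect. This gives the Monge inequality

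$$\delta(x,y)+\delta(x',y')\le\delta(x,y')+\delta(x',y).\tag{1}$$

Draw $e$ horizontally, with the first triangle of $U$ above it. A *site* $S$ is a wave function $g(x)=w+|cx|$ on an interval $I\subseteq e$, with $c$ strictly below $e$. Define

$$G_S(y)=\min_{x\in I}\big(g(x)+\delta(x,y)\big),\qquad G_S(t_j)=\min_{y\in t_j}G_S(y).$$

**External Voronoi diagrams.** We first show how to find the target that a site reaches earliest.

**Lemma 5.** After $\tilde O(mr)$ preprocessing, given a site $S$ and a range of indices, we can find in $\tilde O(1)$ time the minimum of $G_S(t_j)$ over the range, together with a minimizing index $j$ and point $x\in I$.

*Proof.* The function $h_j(x)=\delta(x,t_j)$ on $e$ has $O(r)$ arcs of constant complexity. The funnel algorithm [10] finds them in $O(r)$ time. For an edge target, attach a perpendicular half-infinite strip to it and place the source at infinity.

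Build a balanced tree over the targets. At each node compute the lower envelope $h$ of its functions $h_j$, and build a balanced tree over the arcs of $h$. The total size is $\tilde O(mr)$. A query splits into $\tilde O(1)$ partial arcs, which we handle directly, and $\tilde O(1)$ canonical sequences of consecutive arcs.

Consider one sequence, whose arcs lie over intervals $P_1,\dots,P_k$ from left to right. For $c$ below $e$ put

$$\varphi_i(c)=\min_{x\in P_i}\big(|cx|+h(x)\big).$$

Call $i$ *nearest* at $c$ if it minimizes $\varphi_i(c)$, with ties going to the smaller index. The resulting partition of the lower half-plane is our external Voronoi diagram. It has two properties, which also hold for any subset of the arcs.

1. For $i<i'$, the difference $\varphi_i-\varphi_{i'}$ is nondecreasing along every horizontal line. This follows by uncrossing two segments, as in (1).
2. If $i$ is nearest at $c$, it is nearest along the whole segment from $c$ to its minimizing point. Hence the depths below $e$ at which $i$ is nearest somewhere form an initial interval.

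We sweep downwards, keeping a list that initially contains all indices. For each index in the list, compute the supremum of the depths at which it is nearest somewhere when it competes only with its list neighbours. This is an algebraic problem of constant size. Repeatedly delete the index with the smallest supremum and update its neighbours. Keeping all versions of the list in a persistent search tree [7] takes $\tilde O(k)$ time.

For a query point $c$ at depth $b$, take the first version in which all suprema exceed $b$. No deleted index is nearest at a depth greater than $b$. By continuity, the list therefore attains the minimum at $c$.

Every listed index beats its neighbours somewhere at depth $b$. By property 1, the test "$\varphi_i(c)$ is at most the value of the next listed index" is then false on a prefix of the list and true on the rest. Binary search finds the minimum. ∎

**The dispatcher.** Suppose now that sites arrive over time. Let $f$ be the lower envelope of the sites so far, and let

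$$F(y)=\min_S G_S(y)=\min_{x\in e}\big(f(x)+\delta(x,y)\big).$$

We require two things of a site $(g,I)$ that arrives at time $\tau$: that $g\ge\tau$ on $I$, and that $g\le f$ in the interior of $I$. The *dispatcher* decides which sites are forwarded to which targets.

**Lemma 6.** For $N$ sites, the dispatcher takes $\tilde O(N+m)$ time and *reports* $O(N+m)$ pairs $(S,j)$. In each report, $G_S(t_j)$ is at least the current time. Suppose that $y\in t_j$ satisfies $F(y)\le D$ at some time not exceeding $D$. Then a pair $(S,j)$ with $G_S(y)\le D$ is reported before the clock exceeds $D$.

*Proof.* Let $V_j=\min_{y\in t_j}F(y)$. Each index $j$ has an *owner*, a site attaining $V_j$, and is either *open* or *closed*. We store maximal runs of indices with the same owner and status in a search tree. Lemma 5 gives the smallest $V_j$ in each open run. When the clock reaches this value, we report that index with its owner and close it. We maintain the following invariant.

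> For every $j$ and $y\in t_j$, there is a site $S$ with $G_S(y)=F(y)$ such that either $(S,j)$ has been reported, or $j$ is open and owned by $S$.

An index cannot remain open after the clock passes $V_j$, so the invariant implies the last claim of the lemma.

The first site owns all indices, which are open. Consider a later site $S=(g,[a,b])$, and write $G=G_S$. In what follows $f$, $F$ and $V_j$ refer to the state before its arrival. Put

$$A(y)=\min_{x\le a}\big(f(x)+\delta(x,y)\big),\qquad B(y)=\min_{x\ge b}\big(f(x)+\delta(x,y)\big).$$

By (1), $G-A$ is nonincreasing along $\Gamma$ and $G-B$ is nondecreasing. Since $g\le f$ on $(a,b)$, the new value of $F$ is $\min(A,B,G)$.

Give index $j$ the label C if $G(t_j)\le V_j$. Otherwise, the point $x\in e$ at which its owner attains $V_j$ lies outside $(a,b)$. Give $j$ the label L if $x\le a$, and R if $x\ge b$. Lemma 5 computes a label in $\tilde O(1)$ time. We need two facts.

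- If $j$ is labelled L, then $G>A$ at some point of $t_j$, and hence on all earlier targets. So $S$ improves no point of these targets, and none of them is labelled C. The symmetric statement holds for R.
- If $i<k$ are both labelled C, then $G\le A$ at some point of $t_i$, and $G\le B$ at some point of $t_k$. So $S$ is optimal at every point of every target strictly between them.

Give index $0$ the label L and index $m+1$ the label R. Binary search finds an index $\alpha$ labelled L such that $\alpha+1$ is not labelled L. If $\alpha+1$ is labelled R, let $\beta=\alpha+1$. Otherwise, a second search finds $\beta>\alpha+1$ labelled R such that $\beta-1$ is not labelled R. In this case $\alpha+1$ is labelled C, and by the first fact so is $\beta-1$. Neither search needs the labels to be sorted.

We report $(S,\alpha)$ and $(S,\beta)$, ignoring the sentinels. If $\beta>\alpha+1$, we also report each of $\alpha+1$ and $\beta-1$ with its old owner, provided that it is open. We then make $\alpha+1,\dots,\beta-1$ an open run owned by $S$. By the two facts, all owners are correct and the invariant is preserved.

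Each arrival creates $O(1)$ runs and reports, and deleted runs are charged to their creation. A closed index $j$ is reopened at time $\tau$ only if $G(t_j)\le V_j\le\tau$. Since $g\ge\tau$, this forces $t_j$ to touch $e$, so $j\in\{1,m\}$. Hence there are at most $m+2N$ closings. ∎

## 4 An $\tilde O(n^{15/8})$-time algorithm

**Windows.** The algorithm *settles* vertices as in Dijkstra's algorithm, assigning a value $w(u)$ to each. A *window* consists of a settled vertex $u$, its *root*, and a sleeve from $u$ to a gate. Its *rays* are the segments from $u$ that traverse the sleeve. They end in a closed interval of the gate, on which the window defines the wave function $w(u)+|cx|$. Here $c$ is the unfolded position of $u$.

We keep a window only if its rays span a positive angle and its sleeve meets no gate twice, counting the final gate. Only the two extreme rays can contain a vertex other than the root.

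A window is represented by $w(u)$, $c$, its interval, and a persistent set of the gates that it meets. Suppose that a window $W$ ends at $e$ and heads into $R$, and that $t_j$ is an edge target. Let $W\cdot j$ be the window obtained by appending the $j$-th sleeve to $W$.

A ray traverses this sleeve exactly when it has the left endpoints of the crossed edges on its left and the right endpoints on its right. We precompute the convex hulls of these two point sets in the unfolding. Then $W\cdot j$ is obtained in $\tilde O(1)$ time by finding tangents from $c$.

**The algorithm.** Each gate has the structure of Lemma 3, which receives offers from both sides. Each side of each gate has a dispatcher. Every vertex has a tentative distance, initially $0$ for $s$ and infinite otherwise. A global priority queue advances the clock to the next event of any of these structures.

Whenever a window is created, we discard the part of its wave function that is smaller than the current time. The remainder has at most two monotone parts of positive length, which we offer at its gate. There are three kinds of events.

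1. *The clock reaches the tentative distance of an unsettled vertex $u$.* Settle $u$ with this value. For each copy of $u$, apply Theorem 2 in its piece and lower the tentative distances of the vertices there. Create a window for each distinct sleeve with root $u$ in the output. On each gate incident to $u$, also offer the function $w(u)+|ux|$.

2. *An arc of a window $W$ is announced at a point $x_0$.* Consider the dispatcher of the side into which $W$ heads, and its envelope $f$. Starting at $x_0$, follow the offer in its increasing direction for as long as it is defined and is at most $f$. Give this portion to the dispatcher as a site, labelled by $W$.

3. *A pair $(S,j)$ is reported.* If $t_j$ is a vertex, lower its tentative distance to $G_S(t_j)$. Otherwise, let $W$ be the label of $S$, and create $W\cdot j$ unless this was done before.

In the second event, the announced offer is lowest among all offers along its arc, and earlier sites are parts of offers. So the new site contains the entire arc and meets the requirements of Section 3. We keep $f$ in a search tree and delete the arcs of $f$ that the site passes over, so this step takes amortized $\tilde O(1)$ time. Announcements of the offers $w(u)+|ux|$ cause no action.

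Every value produced by the algorithm is the length of an actual path from $s$, and no value is smaller than the time at which it is produced.

**Correctness.** Call an interior point $y$ of a gate *served* if some offer has the value $d(y)$ at $y$.

**Lemma 7.** When the clock shows $\tau$, every vertex $v$ with $d(v)<\tau$ is settled with $w(v)=d(v)$, and every interior point $y$ of a gate with $d(y)<\tau$ is served. When no events remain, this holds with $\tau=\infty$.

*Proof.* Let $D$ be the smallest distance of a vertex that violates the claim, or let $D=\tau$ if there is none. We show that all gate points with $d(y)<D$ are served, and then that no violating vertex exists. We start with an auxiliary claim.

> $(*)$ Suppose that $x$ is served, $d(x)<D$, and a shortest path from $s$ crosses a gate $e$ at $x$ into $R$. Then the dispatcher of $e$ and $R$ has $f(x)=d(x)$ by time $d(x)$.

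Offers have intervals of positive length and are never below the continuous function $d$. So $x$ lies in the closure of an arc of the envelope whose value at $x$ is $d(x)$. This arc is announced by time $d(x)$. Its path to $x$ is shortest, so by Observation 1(a) it also heads into $R$. The resulting site contains $x$, which proves $(*)$.

*Points on gates.* Let $k(y)$ be the smallest number of gates crossed before $y$ by the last segment of a shortest path to $y$. Call $y$ *exceptional* if $k(y)>0$ and some shortest path to $y$ passes straight through its last vertex, making an angle of exactly $\pi$ on one side.

There are finitely many exceptional points. Indeed, each vertex has finitely many shortest paths, each of them has at most two straight continuations, and a shortest continuation crosses each gate at most once. We show by induction on $k(y)$ that every non-exceptional $y$ with $d(y)<D$ is served.

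Suppose that $k(y)=0$. Among the shortest paths to $y$ whose last segment lies within one piece, choose one whose last vertex $u$ maximizes $d(u)$. The vertex $u$ was settled correctly. In the ensuing application of Theorem 2, an interval containing $y$ has root $u$, since any other root would contradict maximality. So $y$ was served at that event.

Suppose that $k(y)>0$. Take a shortest path attaining $k(y)$, and let $x$ be its last gate crossing before $y$, where it enters a piece $R$. Then $k(x)<k(y)$. The point $x$ is not exceptional, since a path witnessing this would extend to one for $y$. So $x$ is served.

The subpath from $x$ to $y$ is a passage. By Lemma 4(i) and $(*)$, a copy of $y$ in some target $t_j$ has $F(y)=d(y)$ by time $d(x)$. By Lemma 6, a pair $(S,j)$ with $G_S(y)=d(y)$ is reported by time $d(y)$. Let $W$ be the label of $S$.

We thus have a shortest path that follows a ray of $W$ and then a path in $U$ to $y$. Since $k(y)>0$, the portion in $U$ contains no vertex. The path is therefore straight from the root of $W$ to $y$. Since $y$ is not exceptional, this segment is vertex-free. So it is a non-extreme ray of $W\cdot j$, and by Observation 1(b) it meets no gate twice. Hence $W\cdot j$ is created by time $d(y)$, and one of its offers serves $y$.

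Only finitely many offers have been made so far, and they are continuous on closed intervals. Taking limits shows that the exceptional points with $d(y)<D$ are served as well.

*Vertices.* Let $v$ be a violating vertex with $d(v)=D<\tau$. Clearly $v\ne s$. If some shortest path to $v$ has its last segment within one piece, then $v$ received the tentative distance $d(v)$ when the first endpoint of that segment was settled.

Otherwise, take any shortest path to $v$, and let $x$ be its last gate crossing, where it enters a piece $R$. By Observation 1(b), $v$ is not an endpoint of that gate. All shortest $x$-to-$v$ paths in $R$ are vertex-free, or we would be in the previous case. The point $x$ is served. By Lemma 4(ii), $(*)$ and Lemma 6, a report gives $v$ the tentative distance $d(v)$ by time $d(v)$.

In both cases $v$ is settled correctly, a contradiction. ∎

**Running time.** The main point is that few windows are ever announced, however many are offered.

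**Lemma 8.** On each gate $e$, the announced offers belong to $O(n)$ windows.

*Proof.* Suppose that an arc is announced at $x_0$ at time $\tau$. No offer is below $\tau$ just beyond $x_0$, so Lemma 7 and continuity give $d(x_0)\ge\tau$. Hence the ray of this window to $x_0$ ends a shortest path from $s$. Choose one such ray for each announced window.

We use a standard consequence of Euler's formula. A loopless multigraph on the sphere with $O(n)$ vertices has $O(n)$ edges if every two parallel edges have a vertex on each side. We count dummy vertices too, so a part of the sphere that is bounded by paths in $\mathcal S$ and contains no vertex is flat.

First consider the chosen rays that contain a vertex other than their root. The portion of such a ray up to its first such vertex is the last segment of a shortest path to that vertex. By Observation 1(a), distinct segments of this kind have disjoint interiors. Two of them cannot bound a flat disk, so there are $O(n)$ such segments.

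Each of these rays is extreme in its window, so the window contains all rays immediately on one side of the segment. Two windows on $e$ with the same segment and side would share a ray, and then one of their sleeves would meet $e$ twice. So this case accounts for $O(n)$ windows.

The remaining rays are vertex-free and end in the interior of $e$. Consider those that arrive from one fixed side. By Observation 1 they have disjoint interiors, meet $e$ only at their ends, and are not rooted at endpoints of $e$. Contract to a point the smallest subinterval of $e$ that contains their ends.

Two rays with the same root now form parallel edges. One side contains the endpoints of $e$. If the other side contained no vertex, it would come from a flat triangle. The two rays would then cross the same edges, and so belong to the same window. Hence there are $O(n)$ of these rays as well. ∎

Each window makes at most two offers. By Lemmas 3 and 8, each dispatcher therefore receives $\tilde O(n)$ sites. By Lemma 6 it makes $\tilde O(n+r^3)$ reports, each of which creates at most one window.

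Preprocessing a dispatcher, including the convex hulls, takes $\tilde O(r^4)$ time by Lemmas 4 and 5. Settling a copy of a vertex takes $\tilde O(r^3)$ time, including the handling of its offers. The total time is

$$\tilde O\!\left(\frac n{\sqrt r}\,(n+r^4)+nr^3\right),$$

which is $\tilde O(n^{15/8})$ for $r=\lceil n^{1/4}\rceil$.

**Retrieving the shortest path.** When a vertex is settled, we record the direction from which its path arrives. Theorem 2 or the funnel algorithm gives this direction in $O(r)$ time. To report a path to $t$, we walk straight from $t$ in the recorded direction until we meet a vertex, and repeat from there. The walk traces a shortest path backwards, so it takes $O(n)$ time by Observation 1(b).

Together with the construction in the next section, this proves our main result.

**Theorem 9.** Let $\mathcal S$ be a polyhedral surface of genus zero with $n$ triangles, possibly nonconvex and possibly with boundary. The exact distances from a source to all vertices of $\mathcal S$ can be computed deterministically in $\tilde O(n^{15/8})$ time. A shortest path to any vertex can then be reported in $O(n)$ time.

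## 5 Constructing the sleeves

It remains to prove Lemma 4. We apply Theorem 2 from every vertex $v$ of $R$. For each interval on $e$ whose root is $v$ itself, we output its sleeve in reverse, skipping the two endpoints of $e$. These $O(r^2)$ sleeves satisfy (ii), because an interval with another root gives a shortest path that is not vertex-free.

For (i), overlay all these divisions of $e$. This breaks the interior of $e$ into $O(r^2)$ *classes*, each a single point or an open interval. For $x$ in a class $J$, Theorem 2 gives a shortest path in $R$ from $x$ to each vertex. Let $T(x)$ be the union of these paths. It is connected, and it contains $e$ and all vertices of $R$. By Observation 1, its segments do not cross, and each edge of $R$ is crossed $O(r)$ times.

The segments of $T(x)$ cut the triangles of $R$ into $O(r^2)$ convex cells, of which $O(r)$ are incident to $x$. A *fragment* is a component of an interior edge of $R$ after $T(x)$ is removed. Let $H(x)$ be the graph whose nodes are the cells, with one edge across each fragment.

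A gate of $R$ either lies in $T(x)$ or has its interior disjoint from $T(x)$. In the latter case we call it *free*. A free gate borders exactly one cell.

**Lemma 10.** The graph $H(x)$ is a forest, and each of its components borders $O(1)$ free gates. Every passage from $x$ follows a path in $H(x)$ from a cell incident to $x$ to the cell of a free gate.

*Proof.* A cycle in $H(x)$ gives a simple closed curve on the sphere that avoids $T(x)$ and crosses some fragment exactly once. This curve separates the two ends of the fragment. Both ends lie in the connected set $T(x)$, which is impossible.

Next, the far side of each gate of $R$ lies in one of the $O(1)$ holes of the region containing $R$. Suppose that a component borders two free gates facing the same hole. Join them by a curve through the component, and close this curve through the hole. It avoids $T(x)$ and separates the endpoints of either gate, which is again impossible.

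Finally, suppose that a passage meets $T(x)$ at a point other than $x$. This point is not a vertex, so a path of $T(x)$ continues past it. By Observation 1(a), that path coincides with the passage there. It must then follow the passage until it meets a vertex. But the passage contains no vertex and ends transversally on the boundary of $R$, a contradiction.

So the passage ends on a free gate and crosses interior edges only in fragments. It crosses each at most once, and hence follows a path in $H(x)$. ∎

Let $J$ be an open interval. As $x$ moves within $J$, only the first segments of the paths in $T(x)$ move. They move continuously in fixed sleeves, remain vertex-free, and never cross another segment. The order in which segments meet the boundary of each triangle is therefore constant. So $H(x)$ is the same for all $x\in J$, as are the triangles of its cells and its incidences with $x$ and with the gates.

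It thus suffices to process one point $x$ from each class. We build $H(x)$ in $\tilde O(r^2)$ time and root each of its trees. For every cell incident to $x$, and every free gate bordering its component, we list the tree path between them. A passage crosses each edge at most once, so we abandon a path once it has more cells than a passage could visit, namely $O(r)$. We output the triangle sequences of the remaining paths if they are sleeves starting at $e$.

Each class contributes $O(r)$ sleeves in $\tilde O(r^2)$ time. Over all classes, we obtain $O(r^3)$ sleeves in $\tilde O(r^4)$ time, and by Lemma 10 they satisfy (i). This completes the proof of Lemma 4. ∎

## 6 Final remarks

The main remaining question is whether nonconvex surfaces admit a nearly linear algorithm, as convex ones do. Reducing the preprocessing of a piece to nearly linear time would bring our bound down to $\tilde O(n^{3/2})$. Going further seems to require moving many waves across a gate at once. The recursion of [4], which we did not use, may help with the first step. It would also be interesting to handle surfaces of higher genus. We used genus zero in the $r$-division and in Lemmas 8 and 10.
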